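\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,mathtools,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\loss}{loss}
\newcommand{\E}{\mathbb{E}}
\newcommand{\snr}{\mathsf{snr}}
\newcommand{\inr}{\mathsf{inr}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\allowdisplaybreaks

\begin{document}

\title{The Sum Capacity of Gaussian Interference Channels Cannot Be Approximated within Any Subpolynomial Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
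\maketitle

\begin{abstract}
We consider the $K$-user scalar Gaussian interference channel at low power. Serving only the best user comes within a factor $K$ of the sum capacity. We prove that no algorithm, whatever its running time, comes within a factor $K^{o(1)}$. Every computable upper bound exceeds the sum capacity by a factor $K^{\epsilon}$ for infinitely many $K$, where $\epsilon>0$ depends on the bound. This remains true when the signal-to-noise ratio is arbitrarily small and every cross link is arbitrarily weak compared with the direct links. The proof reduces the capacity of certain networks to a problem about noncommuting covariance matrices, and relates that problem to quantum graph coloring, which is undecidable by $\mathrm{MIP}^*=\mathrm{RE}$. The method extends to covert communication. We determine the covert capacity region of a class of large networks in the square-root regime. Treating interference as noise is optimal there, but the resulting sum capacity is equally inapproximable.
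\end{abstract}

\section{Introduction}\label{sec:intro}
The capacity region of the Gaussian interference channel (IC) is unknown even for two users, and much of the progress on it has come from approximation. For two users the region is known to within one bit \cite{ETW}, and treating interference as noise (TIN) attains the sum capacity if the cross links are weak enough \cite{AV,SKC,MK}. For $K$ users, TIN is within $\log_2(3K)$ bits per user under a condition on the link strengths \cite{GNAJ}. General $K$-user networks are delicate at high signal-to-noise ratio (SNR), where the degrees of freedom are discontinuous in the gains \cite{EO}. One might still hope for a coarse answer, such as a formula for the sum capacity that is correct up to a constant or logarithmic factor.

Such a formula looks most plausible at low power. In a fixed network, interference has no first-order effect as the power vanishes \cite{Verdu}. Covert communication forces this limit, because hiding from a warden allows only on the order of $\sqrt n$ nats in $n$ channel uses \cite{Bash,WWZ}. Exact covert capacity regions have accordingly been found for multiple access channels \cite{AB} and degraded broadcast channels \cite{SW}. Cho and Lee \cite{ChoLee} found the region for $K$-user ICs: TIN is optimal, and the cross gains do not appear in the answer. These results keep the number of users fixed, while for large covert networks scaling laws are known \cite{CLT}. On the negative side, optimal power allocation for TIN is NP-hard \cite{LZ}, but this concerns the running time needed to optimize one scheme. Undecidability is known for network coding \cite{Li}, for channels with memory \cite{EPG}, and for a capacity of quantum channels \cite{BMZ}.

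Here we show that the coarse formula does not exist, even at low power. Every computable upper bound on the sum capacity of the scalar Gaussian IC is off by a factor polynomial in $K$ on infinitely many networks. Since a factor $K$ is trivial, polynomial ratios are the best that can be computed. We then return to covert communication and let the number of users grow with the blocklength, so that the total interference no longer vanishes. We characterize the covert capacity region in this regime and show that the same obstruction appears.

The proof has two parts. The first is a converse, valid for arbitrary codes, that replaces many faint interferers by Gaussian noise. It uses a noisy copy of each input as a genie, in the spirit of \cite{ETW,AV}. The genie is analyzed by stochastic localization \cite{Eldan,EM}, whose use in central limit theorems is due to \cite{EMZ}. The second part shows that the remaining optimization over covariance matrices contains quantum graph coloring, which is undecidable by the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP} and a reduction of Harris \cite{Harris}. Encoding a game by its conflict graph goes back to \cite{FGLSS}, and to \cite{MRV} for entangled players. Amplifying a gap by lexicographic products goes back to \cite{GJ}. The new difficulty is that a receiver can null interference that is not orthogonal to its own signal. We handle this with a trace-norm inequality that can be iterated along the product.

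Section~\ref{sec:problem} formulates the problem, and Section~\ref{sec:results} states the main theorem, which is proved in Section~\ref{sec:proof}. Section~\ref{sec:exten} treats covert networks and perturbed channel gains. Section~\ref{sec:concl} concludes.

\textbf{Notation}: Logarithms are natural, and $\mathcal K:=\{1,\dots,K\}$. Vectors in $\mathbb R^n$ are in boldface, $|\cdot|$ is the Euclidean norm, and $\|\bX\|_{L^2}:=(\E|\bX|^2)^{1/2}$. Matrices are real unless stated otherwise, and $\succeq$ is the positive semidefinite order. For a $d\times d$ matrix $A$, we write $\tau(A):=\tr(A)/d$. The operator, Frobenius and trace norms are $\|A\|$, $\|A\|_F$ and $\|A\|_1$. A contraction is a matrix with $\|A\|\le1$. Projections are orthogonal, and $P^\perp:=I-P$. The non-Gaussianity of a random vector $\bV$ is
\begin{align}\label{eqn:nongauss}
\mathcal D(\bV):=\tfrac12\log\det\big(2\pi e\Cov(\bV)\big)-h(\bV)=\min_{Q\text{ Gaussian}}D(P_{\bV}\|Q).
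\end{align}

\section{Problem Formulation}\label{sec:problem}
In a $K$-user Gaussian IC, receiver (Rx) $k$ observes
\begin{align}\label{eqn:channel}
\bY_k=\sum_{j\in\mathcal K}g_{kj}\bX_j+\bN_k
\end{align}
over $n$ channel uses. Here $\bX_j\in\mathbb R^n$ is the input of transmitter (Tx) $j$, the gains $g_{kj}$ are real constants known to everyone, and the noises $\bN_k\sim\mathcal N(0,I)$ are independent.

\begin{definition}
In a code of blocklength $n$, Tx $k$ maps a message $W_k$, uniform over $M_k$ values, to a codeword with $|\bX_k|^2\le n$, and Rx $k$ estimates $W_k$ from $\bY_k$. The messages are independent. A tuple $(R_k)$ is achievable if some sequence of codes has $\liminf\frac1n\log M_k\ge R_k$ for all $k$ and vanishing probability of error. The sum capacity $C_\Sigma$ is the supremum of $\sum_kR_k$ over achievable tuples.
\end{definition}

With $C_k:=\frac12\log(1+g_{kk}^2)$, we always have
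\begin{align}\label{eqn:trivial}
\max_kC_k\le C_\Sigma\le K\max_kC_k .
\end{align}
Our result already holds for networks that are described by a graph and two numbers.

\begin{definition}
A graph network is given by a simple undirected graph on $\mathcal K$ and positive rationals $\snr$ and $\inr$. Its gains are $g_{kk}=\sqrt{\snr}$, $g_{kj}=\sqrt{\inr}$ if $j$ and $k$ are adjacent, and $g_{kj}=0$ otherwise. It is $\eta$-weak if $\snr\le\eta$ and $\inr\le\eta\,\snr$.
\end{definition}

\begin{definition}
A computable upper bound on a class of networks is an algorithm that, given any network in the class, halts and outputs a rational number $\hat C\ge C_\Sigma$. Its running time is not restricted.
\end{definition}

\section{Main Results}\label{sec:results}
\begin{theorem}\label{thm:main}
Fix a rational $\eta>0$. For every computable upper bound $\hat C$ on the $\eta$-weak graph networks, there is an $\epsilon>0$ such that, for infinitely many $K$, some $\eta$-weak graph network with $K$ users satisfies
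\begin{align}
\hat C\ge K^{\epsilon}\,C_\Sigma .
\end{align}
Consequently, if $f(K)\ge1$ is computable and $f(K)=K^{o(1)}$, then no algorithm approximates $C_\Sigma$ within a factor $f(K)$ on these networks.
\end{theorem}

The second statement follows from the first, since multiplying such an approximation by $f(K)$ gives a computable upper bound within a factor $f(K)^2$. We make three comments.
\begin{enumerate}
\item The theorem applies to every bound that can be evaluated numerically, however it is derived. Any such outer bound is off by a polynomial factor infinitely often. No such inner bound stays within a factor $2^{(\log K)^{0.99}}$ of the sum capacity. In particular, no numerically evaluable single-letter or finite-letter formula gives the sum capacity up to a constant or polylogarithmic factor.
\item In the hard networks each cross link is negligible, but the total interference at a receiver is not. This is what separates them from the low-power limit of a fixed network in \cite{Verdu,ChoLee}.
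\item The obstruction does not come from lattice alignment or from decoding interference. On the hard networks, Gaussian codebooks with TIN are nearly optimal (Lemma~\ref{lem:outer}). What cannot be computed is how well the users can do by choosing their signal subspaces, when the dimension is unrestricted.
\end{enumerate}

\begin{remark}
The exponent $\epsilon$ depends on the algorithm, and we do not prove that a single exponent works for all algorithms. The rates per user in the hard networks are small, so the theorem does not exclude an approximation to within a fixed number of bits per user.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Relation to Quantum Graph Coloring}\label{subsec:relation}
Let $G$ be a graph with $m$ vertices. Its conflict graph has vertex set $\mathcal V_0:=V(G)\times\{1,2,3\}$, of size $\nu:=3m$. We write $(x,a)\sim(y,b)$ if $x=y$ and $a\ne b$, or if $xy$ is an edge of $G$ and $a=b$.

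A \emph{quantum $3$-coloring} of $G$ is a family of projections $(P_v)_{v\in\mathcal V_0}$ on a nonzero finite-dimensional complex space such that $\sum_aP_{x,a}=I$ for all $x$, and $P_uP_v=0$ whenever $u\sim v$. We also define
\begin{align}
\loss(G):=\inf\sum_{u\sim v}\langle\psi,(M_u\otimes M'_v)\psi\rangle .
\end{align}
The infimum is over unit vectors $\psi$ in a tensor product of two finite-dimensional spaces, and over positive semidefinite matrices with $\sum_aM_{x,a}=I$ and $\sum_aM'_{x,a}=I$ for all $x$. Thus $\loss(G)=0$ means that entangled players can win the $3$-coloring game of $G$ with probability arbitrarily close to one.

\begin{lemma}[Ji et al.\ \cite{MIP}, Harris \cite{Harris}]\label{lem:mip}
There is an algorithm that maps each Turing machine to a graph $G$ with the following properties. If the machine halts, then $G$ has a quantum $3$-coloring. If it does not halt, then $\loss(G)>0$.
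\end{lemma}

The two references combine as follows. In \cite{MIP}, a machine is mapped to a synchronous game that has a perfect finite-dimensional strategy if the machine halts, and has entangled value at most $1/2$ otherwise. In \cite{Harris}, any synchronous game is mapped to a $3$-coloring game in a way that preserves, in both directions, the existence of a perfect finite-dimensional strategy and the existence of a perfect limit of such strategies. See \cite{CM} for a version with a constant gap, which we do not need.

For $r\ge1$, let $\mathcal V:=\mathcal V_0^r$. Two distinct words $u,v\in\mathcal V$ are adjacent, again written $u\sim v$, if $u_i\sim v_i$ at the first position $i$ where they differ. For positive integers $\beta$ and $L$, let $\mathsf N(G,r,\beta,L)$ be the graph network with the $K=\nu^rL$ users $(v,\ell)\in\mathcal V\times\{1,\dots,L\}$, in which $(u,\ell')$ and $(v,\ell)$ are adjacent if and only if $u\sim v$, and
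\begin{align}
\snr=\gamma:=3^{-r},\qquad \inr=\beta\gamma/L .
\end{align}

\begin{lemma}\label{lem:gap}
The sum capacity of $\mathsf N(G,r,\beta,L)$ satisfies the following.
\begin{enumerate}
\item[(i)] If $G$ has a quantum $3$-coloring, then $C_\Sigma\ge K\gamma/3$ for all $r,\beta,L$.
\item[(ii)] If $\loss(G)>0$, then there are $\mu\in(0,1)$ and integers $L_0>\beta_0\ge1$ such that $C_\Sigma\le3\mu^rK\gamma$ for all $r$, when $\beta=\beta_0^r$ and $L=L_0^r$.
\end{enumerate}
\end{lemma}

Theorem~\ref{thm:main} follows from these two lemmas. Suppose that it fails for some $\hat C$. Then for every $\epsilon>0$, we have $\hat C<K^\epsilon C_\Sigma$ on all $\eta$-weak graph networks with sufficiently many users. Given a Turing machine, compute $G$ and run through all $(r,\beta,L)$ for which $\mathsf N(G,r,\beta,L)$ is $\eta$-weak. Stop when $\hat C<K\gamma/3$.

If the machine halts, the search never stops, by (i). If it does not halt, take the networks in (ii). They are $\eta$-weak for large $r$ and have $K=(\nu L_0)^r$. Choose $\epsilon$ with $(\nu L_0)^\epsilon\mu<1$. For large $r$,
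\begin{align}
\hat C<3\big((\nu L_0)^\epsilon\mu\big)^rK\gamma<K\gamma/3,
\end{align}
so the search stops. Hence the non-halting machines would be recursively enumerable, which is false. It remains to prove Lemma~\ref{lem:gap}.

\subsection{Achievability}\label{subsec:ach}
Let $(P_v)$ be a quantum $3$-coloring. Regarding $\mathbb C^d$ as $\mathbb R^{2d}$ makes the projections real. Replacing each $P_{x,a}$ by $P_{x,a}\oplus P_{x,a+1}\oplus P_{x,a+2}$, with colors taken modulo $3$, gives a quantum $3$-coloring with $\tau(P_v)=1/3$ for all $v$. For $v\in\mathcal V$, put $\Pi_v:=P_{v_1}\otimes\dots\otimes P_{v_r}$. Then
\begin{align}\label{eqn:packing}
\tau(\Pi_v)=\gamma,\qquad \Pi_u\Pi_v=0\quad\text{whenever }u\sim v .
\end{align}
Divide time into blocks whose length is the size of these matrices. In each block, Tx $(v,\ell)$ signals in the range of $\Pi_v$ with power $1/\gamma$ per dimension, and Rx $(v,\ell)$ projects onto that range. By \eqref{eqn:packing}, each pair obtains an interference-free Gaussian channel with SNR $1$ on a fraction $\gamma$ of the dimensions. It achieves the rate $\frac\gamma2\log2\ge\gamma/3$, which proves (i).

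\subsection{Converse}\label{subsec:conv}
We first pass from arbitrary codes to covariance matrices (Lemmas~\ref{lem:clt} and \ref{lem:outer}). We then bound the matrix problem (Lemmas~\ref{lem:base} and \ref{lem:amp}).

\subsubsection{Gaussian Approximation of the Interference}
Let $\bX\in\mathbb R^n$ have finite support. Let $\bO_t:=t\bX+\bB_t$, where $\bB$ is an independent standard Brownian motion, and put $\bm_t:=\E[\bX|\bO_t]$ and $\Gamma_t:=\Cov(\bX|\bO_t)$. We use the following standard facts \cite{LS,EM}. The variable $\bO_t$ is a sufficient statistic for $\bX$ given the path up to time $t$. The innovation $\tilde\bB_t:=\bO_t-\int_0^t\bm_s\,ds$ is a standard Brownian motion. Finally,
\begin{align}\label{eqn:filter}
d\bm_t=\Gamma_t\,d\tilde\bB_t,\qquad\text{so that}\qquad \E|\bm_t|^2-|\bm_0|^2=\int_0^t\E\|\Gamma_s\|_F^2\,ds .
\end{align}
The next lemma says that a noisy sum is nearly Gaussian if each summand is hard to estimate at an SNR somewhat above its own. The bound has no explicit dependence on $n$.

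\begin{lemma}\label{lem:clt}
Let $\bX_1,\dots,\bX_J$ be independent, centered and finitely supported, and let $\bN\sim\mathcal N(0,I)$ be independent of them. Let $g_j\ne0$ and $\theta\in(0,1/2]$. Let $e_j$ be the value of $\E|\bm_t|^2$ for the input $\bX_j$ at time $t=g_j^2/\theta$. Then
\begin{align}\label{eqn:clt}
\mathcal D\Big(\sum_jg_j\bX_j+\bN\Big)^{1/2}\le2\theta\sum_j|g_j|\sqrt{e_j}+\Big(\sum_jg_j^2e_j\Big)^{1/2}.
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: one summand.} Fix $j$ and drop the index. By changing the sign of $\bX$, assume $g>0$. Given $C\succeq I/2$, we construct $\bU\sim\mathcal N(0,C)$ independent of $\bX$, a vector $\bU'\sim\mathcal N(0,C')$ with $C'\succeq C$, and an error $\bxi$ such that
\begin{align}\label{eqn:step}
\bU+g\bX=\bU'+\bxi,\qquad
\big\|\E[\bxi|\bU']\big\|_{L^2}\le2\theta g\sqrt e,\qquad
\big\|\bxi-\E[\bxi|\bU']\big\|_{L^2}\le g\sqrt e .
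\end{align}
Let $u:=g^2/\theta$. Take $\bZ_1\sim\mathcal N(0,I)$ and $\bZ_2\sim\mathcal N(0,C-I/2)$, independent of each other and of $(\bX,\bB)$. Define
\begin{align}
\bZ&:=\tilde\bB_u/\sqrt u, & \bU&:=\sqrt{\theta/u}\,\bB_u+\sqrt{1/2-\theta}\,\bZ_1+\bZ_2,\\
\bar\bm&:=\frac1u\int_0^u\bm_t\,dt, & \bU^\circ&:=\sqrt\theta\,\bZ+\sqrt{1/2-\theta}\,\bZ_1+\bZ_2 .
\end{align}
Both $\bU$ and $\bU^\circ$ have law $\mathcal N(0,C)$. Since $u\bX+\bB_u=\tilde\bB_u+u\bar\bm$ and $\sqrt{\theta u}=g$, we have $\bU+g\bX=\bU^\circ+g\bar\bm$. Also $\E\bar\bm=0$ and $\E|\bar\bm|^2\le e$. By \eqref{eqn:filter},
\begin{align}
A:=\E[\bar\bm\bZ^T]=u^{-3/2}\int_0^u\!\!\int_0^t\E\Gamma_s\,ds\,dt\succeq0 .
\end{align}
Write $\bar\bm=A\bZ+\bw$. Then $\E|\bw|^2\le e$, and $\E[\bw|\bZ]$ contains only Hermite polynomials of degree at least two. The vector $\hat\bZ:=\sqrt{2\theta}\,\bZ+\sqrt{1-2\theta}\,\bZ_1$ is standard Gaussian, and conditioning on it multiplies the component of degree $i$ by $(2\theta)^{i/2}$ in norm (Mehler's formula). Since $\bU^\circ=\hat\bZ/\sqrt2+\bZ_2$,
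\begin{align}\label{eqn:mehler}
\big\|\E[\bw|\bU^\circ]\big\|_{L^2}\le\big\|\E[\bw|\hat\bZ]\big\|_{L^2}\le2\theta\sqrt e .
\end{align}
We absorb the linear part into the Gaussian vector by setting
\begin{align}
\bU':=\bU^\circ+gA\,\E[\bZ|\bU^\circ]=(I+g\sqrt\theta AC^{-1})\bU^\circ,\qquad
\bxi:=g\bar\bm-gA\,\E[\bZ|\bU^\circ].
\end{align}
The covariance of $\bU'$ is $C+2g\sqrt\theta A+g^2\theta AC^{-1}A\succeq C$. In particular, the map $\bU^\circ\mapsto\bU'$ is invertible. Hence $\E[\bxi|\bU']=g\E[\bw|\bU^\circ]$ and $\bxi-\E[\bxi|\bU']=g(\bar\bm-\E[\bar\bm|\bU^\circ])$. Together with \eqref{eqn:mehler}, this proves \eqref{eqn:step}.

\emph{Step 2: all summands.} Start from $\bU_0\sim\mathcal N(0,I/2)$. Given everything generated so far, draw $(\bX_j,\bU_j,\bxi_j)$ from the conditional law of $(\bX,\bU',\bxi)$ given $\bU=\bU_{j-1}$ in Step 1. Each $\bX_j$ is then independent of the past, each $\bU_j$ is Gaussian, and
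\begin{align}
\bU_0+\sum_jg_j\bX_j=\bU_J+\sum_j\bxi_j .
\end{align}
Given $\bU_j$, all later variables are independent of $\bxi_j$. Therefore the vectors $\bxi_j-\E[\bxi_j|\bU_j]$ are orthogonal in $L^2$. By \eqref{eqn:step}, $\|\sum_j\bxi_j\|_{L^2}$ is at most the right-hand side of \eqref{eqn:clt}.

Finally, write $\bN=\bU_0+\bN'$ with $\bN'\sim\mathcal N(0,I/2)$ independent of everything else. By joint convexity, the relative entropy between the law of $\bU_J+\sum_j\bxi_j+\bN'$ and the Gaussian law of $\bU_J+\bN'$ is at most $\E|\sum_j\bxi_j|^2$. Now \eqref{eqn:nongauss} gives the claim.
\end{proof}

\subsubsection{An Outer Bound for Faint Interferers}
For the channel \eqref{eqn:channel}, define
\begin{align}
a_k:=\sum_{j\ne k}g_{kj}^2,\qquad b_k:=\sum_{j\ne k}g_{kj}^4,\qquad \Delta:=3\max_k(a_k^2b_k)^{1/4}.
\end{align}
The next lemma allows secret keys $S_k$, which are needed only in Section~\ref{subsec:covert}.

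\begin{lemma}\label{lem:outer}
Let the pairs $(\bX_k,S_k)$, $k\in\mathcal K$, be independent. Suppose that $\E|\bX_k|^2\le n$ and that $\bX_k$ has finite support given $S_k$. Then there are $n\times n$ matrices $0\preceq\Sigma_k\preceq\Cov(\bX_k)$ such that, with $\Xi_k:=\sum_{j\ne k}g_{kj}^2\Sigma_j$,
\begin{align}\label{eqn:outer}
I(\bX_k;\bY_k|S_{\mathcal K})\le\frac12\log\frac{\det(I+\Xi_k+g_{kk}^2\Sigma_k)}{\det(I+\Xi_k)}+n\Delta,\qquad\forall k\in\mathcal K .
\end{align}
\end{lemma}

\begin{proof}
If $\Delta=0$, this is the maximum entropy bound. Otherwise let $s:=2\Delta$. Give each user an independent observation process $\bO_{j,t}=t\bX_j+\bB_{j,t}$ and an independent time $\zeta_j$, uniform on $[0,s]$. The genie is $T:=(T_j)_{j\in\mathcal K}$, where $T_j:=(S_j,\zeta_j,\bO_{j,\zeta_j})$. The inputs remain independent given $T$. Put
\begin{align}
\tilde\Sigma_j:=\Cov(\bX_j|T_j),\qquad \Sigma_j:=\E\tilde\Sigma_j\preceq\Cov(\bX_j),\qquad
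\tilde\Xi_k:=\sum_{j\ne k}g_{kj}^2\tilde\Sigma_j,
\end{align}
and let $\bV_k:=\bY_k-g_{kk}\bX_k$. Since $I(\bX_k;T|S_{\mathcal K})\le\frac n2\E\zeta_k=ns/4$,
\begin{align}\label{eqn:genie}
I(\bX_k;\bY_k|S_{\mathcal K})\le ns/4+h(\bY_k|T)-h(\bV_k|T).
\end{align}
By the maximum entropy bound and concavity,
\begin{align}\label{eqn:upperent}
h(\bY_k|T)\le\tfrac12\log\det2\pi e(I+\Xi_k+g_{kk}^2\Sigma_k).
\end{align}
If $a_k=0$, then $\bV_k=\bN_k$ and we are done. Otherwise, let $\mathcal D_T$ be the non-Gaussianity of the conditional law of $\bV_k$ given $T$, so that
\begin{align}\label{eqn:lowerent}
h(\bV_k|T)=\tfrac12\E\log\det2\pi e(I+\tilde\Xi_k)-\E\mathcal D_T .
\end{align}

The function $f_j(t):=\E|\E[\bX_j|S_j,\bO_{j,t}]|^2$ is nondecreasing with values in $[0,n]$. Averaging over $\zeta_j$ and using \eqref{eqn:filter}, we get, for every $u>0$,
\begin{align}\label{eqn:avg}
\E[f_j(\zeta_j+u)-f_j(\zeta_j)]\le nu/s,\qquad
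\E\|\tilde\Sigma_j\|_F^2=\big(f_j(s)-f_j(0)\big)/s\le n/s .
\end{align}
Apply Lemma~\ref{lem:clt} conditionally on $T$ to the centered inputs with $g_{kj}\neq0$, $j\ne k$, taking $\theta:=\sqrt{b_k}/(2a_k)\le1/2$. The increments of $\bO_j$ after time $\zeta_j$ form a fresh observation process. So the first bound in \eqref{eqn:avg} gives $\E e_j\le ng_{kj}^2/(\theta s)$. By Minkowski's inequality,
\begin{align}\label{eqn:Dbound}
\E\mathcal D_T\le\frac ns\Big(2\sqrt\theta\,a_k+\sqrt{b_k/\theta}\Big)^2=\frac{8na_k\sqrt{b_k}}s .
\end{align}
On positive semidefinite $M$, the second derivative of $\log\det(I+M)$ in a direction $H$ is at least $-\|H\|_F^2$. By independence and the second bound in \eqref{eqn:avg},
\begin{align}\label{eqn:fluct}
\log\det(I+\Xi_k)-\E\log\det(I+\tilde\Xi_k)\le\tfrac12\E\|\tilde\Xi_k-\Xi_k\|_F^2\le\frac{nb_k}{2s}.
\end{align}
We have $b_k\le a_k\sqrt{b_k}\le\Delta^2/9$. Thus \eqref{eqn:genie}--\eqref{eqn:fluct} give \eqref{eqn:outer} with an error of at most $n\big(\frac s4+\frac{33}{4}\cdot\frac{\Delta^2}{9s}\big)=\frac{23}{24}n\Delta$.
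\end{proof}

\subsubsection{A Trace-Norm Inequality}
In the next lemma, $B_v$ plays the role of a transmit filter and $A_v$ that of a receive filter. The arbitrary matrix $T$ is what allows the inequality to be iterated.

\begin{lemma}\label{lem:base}
If $\loss(G)>0$, then there are $\lambda\in(0,1)$ and $c\ge1$ such that, for all square matrices $T$ and contractions $A_v,B_v$ of any common size,
\begin{align}\label{eqn:base}
\sum_{v\in\mathcal V_0}\|A_vTB_v\|_1\le\lambda m\|T\|_1+c\max_{u\sim v}\|A_uTB_v\|_1 .
\end{align}
\end{lemma}

\begin{proof}
We use two elementary facts.

(F1) For matrices $A_1,\dots,A_k$ and $\varepsilon>0$, there is a projection $P$ with $\|A_lP^\perp\|\le\varepsilon$ for all $l$ and $\|PM\|_1\le\varepsilon^{-1}\sum_l\|A_lM\|_1$ for all $M$. Indeed, let $P$ be the spectral projection of $H:=\sum_lA_l^TA_l$ for the eigenvalues above $\varepsilon^2$. Then $P=\sum_l(PH^{-1}A_l^T)A_l$, with the inverse taken on the range of $P$, and $\|PH^{-1}A_l^T\|\le\varepsilon^{-1}$. The transposed statement also holds.

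(F2) For projections $P,Q$ and any $T$,
\begin{align}\label{eqn:twoblock}
\|PT\|_1+\|TQ\|_1-2\|PTQ\|_1\le\|PTQ^\perp\|_1+\|P^\perp TQ\|_1\le\|T\|_1 .
\end{align}
The first inequality is the triangle inequality. The middle expression equals the trace norm of $PTQ^\perp+P^\perp TQ=\frac12\big(T-(2P-I)T(2Q-I)\big)$, which gives the second.

Suppose that the lemma is false. For each $i\ge2$, take a violation of \eqref{eqn:base} with $\lambda=1-1/i$, $c=i$ and $\|T\|_1=1$. Its left-hand side is at most $3m$, so the maximum in \eqref{eqn:base} is at most $3m/i$. By absorbing the orthogonal polar factor of $T$ into the $A_v$, we may assume $T=\rho\succeq0$ with $\tr\rho=1$. We suppress the index $i$, and write $M\approx M'$ if $\|M-M'\|_1\to0$ as $i\to\infty$. We will construct strategies whose loss tends to zero.

\emph{Step 1: projections.} Apply (F1) with $\varepsilon=i^{-1/4}$ to each $A_v$, and its transpose to each $B_v$. This gives projections $P_v$ and $Q_v$ such that, with $t_v:=\|P_v\rho Q_v\|_1$,
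\begin{align}\label{eqn:proj}
\|P_u\rho Q_v\|_1=O(i^{-1/2})\quad\text{for }u\sim v,\qquad \sum_vt_v\ge m-o(1).
\end{align}

\emph{Step 2: each triangle is tight.} Fix $x\in V(G)$ and label the three vertices $(x,a)$ as $1,2,3$ in any order. The transpose of (F1), applied to $Q_2,Q_3$ with $\varepsilon=i^{-1/4}$, gives a projection $Q$ with $P_1\rho Q\approx0$, $\rho QQ_2\approx\rho Q_2$ and $\rho QQ_3\approx\rho Q_3$. Applying (F2) to $P_2$, $Q_3$ and $T=\rho Q$ gives $t_2+t_3\le\|\rho Q\|_1+o(1)$. Applying it to $P_1$, $Q$ and $T=\rho$ then gives
\begin{align}\label{eqn:triangle}
t_1+t_2+t_3\le\|P_1\rho\|_1+\|\rho Q\|_1+o(1)\le1+o(1).
\end{align}
There are $m$ triangles, so \eqref{eqn:proj} forces $t_1+t_2+t_3\to1$ for each of them. Hence $t_1\approx\|P_1\rho\|_1$, and by \eqref{eqn:twoblock},
\begin{align}\label{eqn:tight}
\|P_1\rho Q^\perp\|_1+\|P_1^\perp\rho Q\|_1\to1 .
\end{align}

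\emph{Step 3: the projections nearly commute with $\rho$.} Choose orthogonal matrices $O,O'$ with $\tr(OP_1\rho Q^\perp)=\|P_1\rho Q^\perp\|_1$ and $\tr(O'P_1^\perp\rho Q)=\|P_1^\perp\rho Q\|_1$. The matrix $U:=Q^\perp OP_1+QO'P_1^\perp$ is a contraction, and $\tr(U\rho)\to1$ by \eqref{eqn:tight}. Therefore
\begin{align}
\|\rho(I-U)\|_1^2\le\|\rho^{1/2}(I-U)\|_F^2\le2-2\tr(U\rho)\to0 .
\end{align}
It follows that $P_1\rho P_1^\perp\approx P_1\rho UP_1^\perp=(P_1\rho Q)O'P_1^\perp\approx0$. The labeling was arbitrary, and transposition exchanges the roles of the $P_v$ and $Q_v$ in \eqref{eqn:proj}. So for every $v$,
\begin{align}\label{eqn:commute}
P_v\rho\approx P_v\rho P_v\approx\rho P_v,\qquad \tr(P_v\rho)\approx t_v\approx\tr(Q_v\rho).
\end{align}

\emph{Step 4: the two families nearly coincide.} With $\sigma:=P_v\rho P_v$, the Cauchy--Schwarz inequality gives
\begin{align}
t_v\approx\|\sigma Q_v\|_1\le\|\sigma^{1/2}\|_F\|\sigma^{1/2}Q_v\|_F\le\tfrac12\big(\tr\sigma+\tr(\sigma Q_v)\big).
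\end{align}
By \eqref{eqn:commute}, $\tr(P_v\rho Q_v)\ge t_v-o(1)$. Hence
\begin{align}
\|\rho^{1/2}(P_v-Q_v)\|_F^2=\tr(P_v\rho)+\tr(Q_v\rho)-2\tr(P_v\rho Q_v)\to0,
\end{align}
so $\rho P_v\approx\rho Q_v$. For $u\sim v$, we conclude that
\begin{align}\label{eqn:orth}
P_uP_v\rho\approx P_u\rho P_v\approx P_u\rho Q_v\approx0 .
\end{align}
On each triangle, expanding the square and using \eqref{eqn:commute} and \eqref{eqn:orth} gives $\|(I-P_1-P_2-P_3)\rho^{1/2}\|_F^2\to0$. Thus $(P_1+P_2+P_3)\rho\approx\rho$.

\emph{Step 5: a strategy.} On each triangle, define
\begin{align}
M_1:=P_1,\qquad M_2:=P_1^\perp P_2P_1^\perp,\qquad M_3:=P_1^\perp P_2^\perp P_1^\perp .
\end{align}
These matrices are positive semidefinite and sum to $I$. By \eqref{eqn:commute} and \eqref{eqn:orth}, $M_2\rho\approx P_2\rho$, and then $M_3\rho\approx P_3\rho$ by Step 4. So $\|(M_v-P_v)\rho^{1/2}\|_F\to0$ for all $v$. The Powers--St\o rmer inequality \cite{PS} states that $\|\rho^{1/2}-\sigma^{1/2}\|_F^2\le\|\rho-\sigma\|_1$ for positive semidefinite $\rho,\sigma$. Taking $\sigma=(2P_v-I)\rho(2P_v-I)$ gives $\|P_v\rho^{1/2}-\rho^{1/2}P_v\|_F\to0$. Let $\psi$ be the unit vector whose coefficient matrix is $\rho^{1/2}$. For $u\sim v$,
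\begin{align}
\langle\psi,(M_u\otimes M_v)\psi\rangle=\tr(M_u\rho^{1/2}M_v\rho^{1/2})\approx\tr(P_u\rho^{1/2}P_v\rho^{1/2})\approx\tr(P_uP_v\rho)\to0 .
\end{align}
Hence $\loss(G)=0$, a contradiction.
\end{proof}

\subsubsection{Amplification}
Iterating Lemma~\ref{lem:base} turns the constant $\lambda$ into a factor that decays exponentially in $r$.

\begin{lemma}\label{lem:amp}
If $\loss(G)>0$, then there are $\mu\in(0,1)$ and an integer $\beta_0\ge1$ with the following property. For all $r\ge1$, $\beta\ge\beta_0^r$ and $d\times d$ matrices $0\preceq\Phi_v\preceq I$, $v\in\mathcal V$,
\begin{align}\label{eqn:amp}
\frac1{\nu^rd}\sum_{v\in\mathcal V}\big\|F_v\Phi_v^{1/2}\big\|_1\le2\mu^{2r}\gamma,
\qquad\text{where }F_v:=\Big(I+\beta\sum_{u\sim v}\Phi_u\Big)^{-1/2}.
\end{align}
\end{lemma}

\begin{proof}
Take $\lambda$ and $c$ from Lemma~\ref{lem:base}. Choose $\kappa\in(0,1]$ so that $\mu^2:=\lambda\nu^{\kappa/2}<1$, and choose $\beta_0$ so that $\beta_0^{\kappa/2}\ge3c/\mu^2$.

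For a prefix $p\in\mathcal V_0^j$, let $\Phi_p$ be the sum of $\Phi_v$ over the words $v$ that begin with $p$. Define $F_p$ by $F_\emptyset:=I$ and
\begin{align}
F_{ph}^{-2}:=F_p^{-2}+\beta\sum_{h'\sim h}\Phi_{ph'},\qquad h\in\mathcal V_0 .
\end{align}
For words of length $r$, this agrees with \eqref{eqn:amp}. Put $T_p:=F_p\Phi_p^{\kappa/2}$.

Fix a prefix $p$ of length less than $r$. Since $F_{ph}^2\preceq F_p^2$, we can write $F_{ph}=A_hF_p$ with a contraction $A_h$. The map $x\mapsto x^\kappa$ is operator monotone \cite{Bhatia}, so $\Phi_{ph}^\kappa\preceq\Phi_p^\kappa$. Thus $\Phi_{ph}^{\kappa/2}=\Phi_p^{\kappa/2}B_h$ with a contraction $B_h$. It follows that
\begin{align}
A_hT_pB_{h'}=F_{ph}\Phi_{ph'}^{\kappa/2}.
\end{align}
For $h'=h$, this is $T_{ph}$. For $h'\sim h$, the scalar inequality $(\beta x)^\kappa\le1+\beta x$ gives $\Phi_{ph'}^\kappa\preceq\beta^{-\kappa}F_{ph}^{-2}$, and so $\|A_hT_pB_{h'}\|\le\beta^{-\kappa/2}$. By Lemma~\ref{lem:base},
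\begin{align}
\sum_{h\in\mathcal V_0}\|T_{ph}\|_1\le\lambda m\|T_p\|_1+cd\beta^{-\kappa/2}.
\end{align}
Let $z_j$ be the average of $\|T_p\|_1/d$ over the prefixes of length $j$. Since $\nu=3m$, we obtain $z_{j+1}\le(\lambda/3)z_j+c\beta^{-\kappa/2}/3$. Also $z_0\le\nu^{r\kappa/2}$, because $\Phi_\emptyset\preceq\nu^rI$. Therefore
\begin{align}
z_r\le(\lambda/3)^r\nu^{r\kappa/2}+c\beta^{-\kappa/2}\le2\mu^{2r}\gamma .
\end{align}
Finally, $\Phi_v\preceq I$ implies $\|F_v\Phi_v^{1/2}\|_1\le\|T_v\|_1$ for $v\in\mathcal V$.
\end{proof}

\subsubsection{Upper Bound on the Sum Capacity}
We now prove Lemma~\ref{lem:gap}(ii). Take $\mu$ and $\beta_0$ from Lemma~\ref{lem:amp} and an integer $L_0\ge81\beta_0^4\nu^3\mu^{-4}$. Let $\beta=\beta_0^r$ and $L=L_0^r$. In $\mathsf N(G,r,\beta,L)$, we have $a_k\le\nu^r\beta\gamma$ and $b_k\le\nu^r\beta^2\gamma^2/L$. Hence
\begin{align}\label{eqn:Delta}
\Delta\le3\nu^{3r/4}\beta\gamma L^{-1/4}\le\mu^r\gamma .
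\end{align}
Consider any code of blocklength $n$, and let $\Sigma_{v\ell}$ be the matrices from Lemma~\ref{lem:outer}. Put $\bar\Sigma_v:=\frac\gamma L\sum_\ell\Sigma_{v\ell}$, so that $\tau(\bar\Sigma_v)\le\gamma$. The interference matrix of each user $(v,\ell)$ is $\beta\sum_{u\sim v}\bar\Sigma_u$.

Let $\Lambda:=\mu^{-2r}$. Split $\bar\Sigma_v=\Lambda\Phi_v+\Sigma'_v$ spectrally, where $\Lambda\Phi_v$ carries the eigenvalues at most $\Lambda$. Then $0\preceq\Phi_v\preceq I$ and $\Phi_v\preceq\bar\Sigma_v$. The first term in \eqref{eqn:outer} is concave in the user's own matrix and decreasing in the interference matrix. With $F_v$ as in \eqref{eqn:amp}, it follows that
\begin{align}
\frac1L\sum_\ell I(\bX_{v\ell};\bY_{v\ell})-n\Delta
&\le\tfrac12\log\det(I+F_v\bar\Sigma_vF_v)\\
&\le\tfrac12\log\det(I+\Lambda F_v\Phi_vF_v)+\tfrac12\log\det(I+\Sigma'_v)\label{eqn:subadd}\\
&\le\tfrac12\sqrt\Lambda\,\big\|F_v\Phi_v^{1/2}\big\|_1+\frac{n\gamma}{2\sqrt\Lambda}.\label{eqn:sqrt}
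\end{align}
Inequality \eqref{eqn:subadd} uses $\|F_v\|\le1$ and the subadditivity of $\log\det(I+M)$ on positive semidefinite matrices. Inequality \eqref{eqn:sqrt} uses $\log(1+x)\le\sqrt x$, together with $\sqrt x\le x/\sqrt\Lambda$ for $x>\Lambda$. Averaging over $v$ and applying Lemma~\ref{lem:amp} and \eqref{eqn:Delta}, we get
\begin{align}
\frac1{nK}\sum_{k\in\mathcal K}I(\bX_k;\bY_k)\le\mu^r\gamma+\tfrac12\mu^r\gamma+\mu^r\gamma\le3\mu^r\gamma .
\end{align}
This holds for every $n$, so Fano's inequality gives $C_\Sigma\le3\mu^rK\gamma$. The proof of Theorem~\ref{thm:main} is complete.

\section{Extensions}\label{sec:exten}

\subsection{Large Covert Networks}\label{subsec:covert}
Fix $q$ clusters and a matrix $\boldsymbol\beta=(\beta_{vu})$ with nonnegative entries and zero diagonal. At blocklength $n$, each cluster contains $L_n$ user pairs. Let $\delta_n\to0$ be the covertness level, and put $p_n:=2\sqrt{\delta_n/n}$. Rx $(v,\ell)$ observes
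\begin{align}
\bY_{v\ell}=\bX_{v\ell}+\sum_u\sqrt{\frac{\beta_{vu}}{L_np_n}}\sum_{\ell'}\bX_{u\ell'}+\bN_{v\ell}.
\end{align}
Each Tx has its own nearby warden, who observes that input alone in independent $\mathcal N(0,I)$ noise. The law $\hat Q^n_{v\ell}$ of this observation must satisfy
\begin{align}\label{eqn:covert}
D\big(\hat Q^n_{v\ell}\,\|\,\mathcal N(0,I)\big)\le\delta_n .
\end{align}
No other power constraint is imposed. As in the Gaussian case of \cite{ChoLee}, we do not limit the key length: each pair shares an arbitrary secret key, independent of the other keys, and each codeword is a function of the message and the key. We consider the many-user regime
\begin{align}\label{eqn:regime}
L_np_n^4\to\infty,\qquad \log L_n=o(np_n).
\end{align}
An example is $\delta_n=1/\log n$ and $L_n=n^3$.

\begin{definition}
A tuple $(R_v)\in\mathbb R_+^q$ is achievable if some sequence of codes satisfies \eqref{eqn:covert}, the probability that any Rx errs tends to zero, and
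\begin{align}
\liminf_{n\to\infty}\frac1{L_n}\sum_\ell\frac{\log M_{v\ell}}{\sqrt{n\delta_n}}\ge R_v,\qquad\forall v .
\end{align}
The covert capacity region is the closure of the set of achievable tuples. The covert sum capacity $\mathsf C(\boldsymbol\beta)$ is the maximum of $\sum_vR_v$ over this region.
\end{definition}

\begin{theorem}\label{thm:covert}
Under \eqref{eqn:regime}, the covert capacity region is the closure of the set of tuples $(R_v)\in\mathbb R_+^q$ with
\begin{align}\label{eqn:region}
R_v\le\tau\Big(\Sigma_v\Big(I+\sum_u\beta_{vu}\Sigma_u\Big)^{-1}\Big),\qquad\forall v,
\end{align}
for some matrices $\Sigma_v\succeq0$ of any common size with $\tau(\Sigma_v^2)\le1$. It is achieved by TIN.

Moreover, for every algorithm that outputs a rational upper bound on $\mathsf C(\boldsymbol\beta)$ for all such integer matrices $\boldsymbol\beta$, there is an $\epsilon>0$ such that, for infinitely many $q$, its output is at least $q^\epsilon\,\mathsf C(\boldsymbol\beta)$ for some $q\times q$ matrix $\boldsymbol\beta$.
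\end{theorem}

For $\boldsymbol\beta=0$, the region is given by $R_v\le1$, the point-to-point constant of \cite{WWZ}. In the proof we write $\varphi(x):=x-\log(1+x)$.

\subsubsection{Achievability}
Fix $d\times d$ matrices $\Sigma_v$ as in the theorem, and let $n':=\lfloor n/d\rfloor$. Each pair in cluster $v$ uses a random codebook as its key. Each codeword consists of $n'$ independent blocks with law $\mathcal N(0,p_n\Sigma_v)$, padded with zeros. The relative entropy at its warden is
\begin{align}
\tfrac{n'}2\tr\varphi(p_n\Sigma_v)\le np_n^2\,\tau(\Sigma_v^2)/4\le\delta_n .
\end{align}
The Rx sees Gaussian interference plus noise, with covariance $I+\sum_u\beta_{vu}\Sigma_u$ in each block. Let $\omega_1,\dots,\omega_d$ be the eigenvalues of $\Sigma_v(I+\sum_u\beta_{vu}\Sigma_u)^{-1}$. For $\varrho\in(0,1)$, Gallager's bound for Gaussian inputs \cite{Gallager} shows that the error probability with $M$ messages is at most
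\begin{align}
M^{\varrho}\prod_{i=1}^d\Big(1+\frac{p_n\omega_i}{1+\varrho}\Big)^{-\varrho n'/2}.
\end{align}
If all $\omega_i$ vanish, take $M=1$. Otherwise take $\log M=\frac{1-\varrho}{1+\varrho}\sqrt{n\delta_n}\,\frac1d\sum_i\omega_i$, up to rounding. Since $\sqrt{n\delta_n}=np_n/2$, the bound is $e^{-\Omega(np_n)}$. By \eqref{eqn:regime}, the union bound over all $qL_n$ users tends to zero. Letting $\varrho\to0$ gives \eqref{eqn:region}.

\subsubsection{Converse}
By the maximum entropy bound, \eqref{eqn:covert} implies that every input satisfies
\begin{align}
|\E\bX_{v\ell}|^2+\tr\varphi\big(\Cov(\bX_{v\ell})\big)\le2\delta_n .
\end{align}
Since $\delta_n\to0$, all eigenvalues of these covariance matrices tend to zero. Hence, uniformly over the users,
\begin{align}\label{eqn:second}
\tau\big(\Cov(\bX_{v\ell})^2\big)\le(1+o(1))\,p_n^2,
\end{align}
and $\E|\bX_{v\ell}|^2\le2np_n$ for large $n$. Apply Lemma~\ref{lem:outer} to the inputs divided by $\sqrt{2p_n}$. The squared cross gains become $2\beta_{vu}/L_n$, so $\Delta=O(L_n^{-1/4})=o(p_n)$ by \eqref{eqn:regime}.

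Undoing the scaling gives matrices $0\preceq\Sigma_{v\ell}\preceq\Cov(\bX_{v\ell})$. Put $\Sigma_v:=(L_np_n)^{-1}\sum_\ell\Sigma_{v\ell}$. By \eqref{eqn:second} and convexity, $\tau(\Sigma_v^2)\le1+o(1)$. Fano's inequality, \eqref{eqn:outer} and $\log\det(I+M)\le\tr M$ give
\begin{align}
\frac{1-o(1)}{L_n}\sum_\ell\log M_{v\ell}\le\frac{np_n}2\Big[\tau\Big(\Sigma_v\Big(I+\sum_u\beta_{vu}\Sigma_u\Big)^{-1}\Big)+o(1)\Big].
\end{align}
Dividing all the $\Sigma_v$ by a common factor $1+o(1)$ restores $\tau(\Sigma_v^2)\le1$, and lowers the right-hand side of \eqref{eqn:region} by at most that factor. So every achievable tuple lies in the stated closure.

\subsubsection{Inapproximability}
Index the clusters by $\mathcal V$, so that $q=\nu^r$. Let $\beta_{vu}=\beta$ if $u\sim v$, and $\beta_{vu}=0$ otherwise. If $G$ has a quantum $3$-coloring, then $\Sigma_v=\Pi_v/\sqrt\gamma$ and \eqref{eqn:packing} give $\mathsf C(\boldsymbol\beta)\ge q\sqrt\gamma$ for all $r$ and $\beta$.

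If $\loss(G)>0$, take $\beta=\beta_0^r$ and $\Lambda:=\mu^{-r}/\sqrt\gamma$. Split $\Sigma_v=\Lambda\Phi_v+\Sigma_v'$ spectrally at $\Lambda$, as before. Then $\tau(\Sigma'_v)\le\tau(\Sigma_v^2)/\Lambda\le1/\Lambda$. Since $F_v\Phi_v^{1/2}$ is a contraction, the right-hand side of \eqref{eqn:region} is at most
\begin{align}
\tau(F_v\Sigma_vF_v)\le\frac\Lambda d\big\|F_v\Phi_v^{1/2}\big\|_1+\frac1\Lambda .
\end{align}
Lemma~\ref{lem:amp} now gives $\mathsf C(\boldsymbol\beta)\le3\mu^rq\sqrt\gamma$. The search argument of Section~\ref{subsec:relation}, run over $(r,\beta)$ with threshold $q\sqrt\gamma$, completes the proof of Theorem~\ref{thm:covert}.

\subsection{Perturbed Channel Gains}\label{subsec:robust}
The separation in Lemma~\ref{lem:gap} does not rely on exact equalities between gains. In $\mathsf N(G,r,\beta,L)$, multiply each nonzero squared gain by any factor in $[1/2,2]$, replace each zero gain by any number whose square is at most $\gamma/K$, and choose all signs arbitrarily.

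In case (i), use Gaussian codebooks with covariance $\Pi_v/\gamma$ and TIN. The new links add interference with covariance at most $I$, so $C_\Sigma\ge\frac{K\gamma}2\log\frac54\ge K\gamma/9$.

In case (ii), take $\beta=2\beta_0^r$. The new links only decrease the first term in \eqref{eqn:outer}, and doubling a squared direct gain at most doubles it. Also $a_k\le3\nu^r\beta\gamma$ and $b_k\le5\nu^r\beta^2\gamma^2/L$, so $\Delta\le\mu^r\gamma$ still holds for a larger $L_0$. This gives $C_\Sigma\le4\mu^rK\gamma$. The polynomial separation therefore holds on open sets of gain matrices.

\section{Conclusion}\label{sec:concl}
We proved that every computable upper bound on the sum capacity of the scalar Gaussian IC is off by a polynomial factor on infinitely many networks, even at low SNR with weak cross links. We also characterized the covert capacity region of a class of large networks, where TIN remains optimal and the sum capacity is equally inapproximable. In both settings the coding scheme is simple, and the difficulty lies in choosing the signal subspaces.

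Two questions remain open. The first is whether Theorem~\ref{thm:main} holds with one exponent for all algorithms, and how close to $1$ that exponent can be. The second is the covert capacity region when the number of users grows more slowly than in \eqref{eqn:regime}, in particular at the order $\sqrt{n/\delta_n}$, where interference through fixed cross gains first becomes comparable to the noise.

\begin{thebibliography}{99}
\bibitem{ETW} R.~H. Etkin, D.~N.~C. Tse, and H.~Wang, ``Gaussian interference channel capacity to within one bit,'' \emph{IEEE Trans. Inf. Theory}, vol.~54, no.~12, 2008.
\bibitem{AV} V.~S. Annapureddy and V.~V. Veeravalli, ``Gaussian interference networks: Sum capacity in the low-interference regime and new outer bounds on the capacity region,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, no.~7, 2009.
\bibitem{SKC} X.~Shang, G.~Kramer, and B.~Chen, ``A new outer bound and the noisy-interference sum-rate capacity for Gaussian interference channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, no.~2, 2009.
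\bibitem{MK} A.~S. Motahari and A.~K. Khandani, ``Capacity bounds for the Gaussian interference channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, no.~2, 2009.
\bibitem{GNAJ} C.~Geng, N.~Naderializadeh, A.~S. Avestimehr, and S.~A. Jafar, ``On the optimality of treating interference as noise,'' \emph{IEEE Trans. Inf. Theory}, vol.~61, no.~4, 2015.
\bibitem{EO} R.~H. Etkin and E.~Ordentlich, ``The degrees-of-freedom of the $K$-user Gaussian interference channel is discontinuous at rational channel coefficients,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, no.~11, 2009.
\bibitem{Verdu} S.~Verd\'u, ``On channel capacity per unit cost,'' \emph{IEEE Trans. Inf. Theory}, vol.~36, no.~5, 1990.
\bibitem{Bash} B.~A. Bash, D.~Goeckel, and D.~Towsley, ``Limits of reliable communication with low probability of detection on AWGN channels,'' \emph{IEEE J. Sel. Areas Commun.}, vol.~31, no.~9, 2013.
\bibitem{WWZ} L.~Wang, G.~W. Wornell, and L.~Zheng, ``Fundamental limits of communication with low probability of detection,'' \emph{IEEE Trans. Inf. Theory}, vol.~62, no.~6, 2016.
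\bibitem{AB} K.~S.~K. Arumugam and M.~R. Bloch, ``Covert communication over a $K$-user multiple-access channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, no.~11, 2019.
\bibitem{SW} Y.~Steinberg and M.~Wigger, ``Covert capacity of degraded broadcast channels,'' arXiv:2605.09353, 2026.
\bibitem{ChoLee} K.-H. Cho and S.-H. Lee, ``Treating interference as noise is optimal for covert communication over interference channels,'' arXiv:2003.04531, 2020.
\bibitem{CLT} K.-H. Cho, S.-H. Lee, and V.~Y.~F. Tan, ``Throughput scaling of covert communication over wireless adhoc networks,'' \emph{IEEE Trans. Inf. Theory}, vol.~66, no.~12, 2020.
\bibitem{LZ} Z.-Q. Luo and S.~Zhang, ``Dynamic spectrum management: Complexity and duality,'' \emph{IEEE J. Sel. Topics Signal Process.}, vol.~2, no.~1, 2008.
\bibitem{Li} C.~T. Li, ``Undecidability of network coding, conditional information inequalities, and conditional independence implication,'' \emph{IEEE Trans. Inf. Theory}, vol.~69, no.~6, 2023.
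\bibitem{EPG} D.~Elkouss and D.~P\'erez-Garc\'ia, ``Memory effects can make the transmission capability of a communication channel uncomputable,'' \emph{Nature Commun.}, vol.~9, 2018.
\bibitem{BMZ} A.~Bhattacharyya, A.~Mehta, and Y.~Zhao, ``On the undecidability of quantum channel capacities,'' arXiv:2601.22471, 2026.
\bibitem{Eldan} R.~Eldan, ``Thin shell implies spectral gap up to polylog via a stochastic localization scheme,'' \emph{Geom. Funct. Anal.}, vol.~23, 2013.
\bibitem{EM} A.~El Alaoui and A.~Montanari, ``An information-theoretic view of stochastic localization,'' \emph{IEEE Trans. Inf. Theory}, vol.~68, no.~11, 2022.
\bibitem{EMZ} R.~Eldan, D.~Mikulincer, and A.~Zhai, ``The CLT in high dimensions: Quantitative bounds via martingale embedding,'' \emph{Ann. Probab.}, vol.~48, no.~5, 2020.
\bibitem{MIP} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen, ``$\mathrm{MIP}^*=\mathrm{RE}$,'' arXiv:2001.04383, 2020.
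\bibitem{Harris} S.~J. Harris, ``Universality of graph homomorphism games and the quantum coloring problem,'' \emph{Ann. Henri Poincar\'e}, 2024, arXiv:2305.18116.
\bibitem{FGLSS} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy, ``Interactive proofs and the hardness of approximating cliques,'' \emph{J. ACM}, vol.~43, no.~2, 1996.
\bibitem{MRV} L.~Man\v{c}inska, D.~E. Roberson, and A.~Varvitsiotis, ``Deciding the existence of perfect entangled strategies for nonlocal games,'' arXiv:1506.07429, 2015.
\bibitem{GJ} M.~R. Garey and D.~S. Johnson, ``The complexity of near-optimal graph coloring,'' \emph{J. ACM}, vol.~23, no.~1, 1976.
\bibitem{CM} E.~Culf and K.~Mastel, ``RE-completeness of entangled constraint satisfaction problems,'' arXiv:2410.21223, 2024.
\bibitem{LS} R.~S. Liptser and A.~N. Shiryaev, \emph{Statistics of Random Processes I}, 2nd ed. Springer, 2001.
\bibitem{PS} R.~T. Powers and E.~St\o rmer, ``Free states of the canonical anticommutation relations,'' \emph{Commun. Math. Phys.}, vol.~16, 1970.
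\bibitem{Bhatia} R.~Bhatia, \emph{Matrix Analysis}. Springer, 1997.
\bibitem{Gallager} R.~G. Gallager, \emph{Information Theory and Reliable Communication}. Wiley, 1968.
\end{thebibliography}

\end{document}
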